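\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,esint}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\eps{{\varepsilon}}
\def\del{{\delta}}
\def\ph{{\varphi}}
\def\d{\partial}
\def\<{\langle}
\def\>{\rangle}
\def\wto{\rightharpoonup}
\def\osc{\mathop{\rm osc}\nolimits}
\def\div{\mathop{\rm div}\nolimits}
\def\qed{\hfill$\Box$\\\strut}
\def\bib#1{\bibitem[#1]{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\sloppy
\title{Global weak solutions for polyharmonic map heat flows in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We construct global weak solutions of the extrinsic $m$-polyharmonic map
heat flow for every order $2m$, every domain dimension $n$, every closed
target, and all initial maps of finite energy. For general targets this was
known if $n\le2m$, and up to $n=8$ for a flow of fourth order. The proof
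rests on a weak compactness theorem for approximately polyharmonic maps
with bounded inner variations. It applies to the energies
$\int|\nabla^mu|^p$ as well.
\end{abstract}

\section{Introduction}

The heat flow is the classical tool for deforming a given map into a
harmonic one, and the first question about it is whether it exists for all
time. For maps from an $n$-dimensional manifold $M$ to a closed manifold
$N\subset\R^L$, it reads
\[
  \d_tu-\Delta u\perp T_uN.
\]
Smooth solutions may blow up, so one looks for weak ones. Approximate
solutions are easy to find. But the energy bounds the nonlinearity only in
$L^1$, and it is not clear that a weak limit solves the equation. If $N$ is
a sphere, the equation is a conservation law and the difficulty disappears
\cite{Ch}. General targets were treated by Struwe \cite{S1} for $n=2$, and
by Chen and Struwe \cite{CS} in 1989 for all $n$. The latter proof depends on
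Struwe's parabolic monotonicity formula \cite{S2}.

No such formula is known for the biharmonic map heat flow
\[
  \d_tu+\Delta^2u\perp T_uN,
\]
and the existence theory has been confined to low dimensions or small data.
In the critical dimension $n=4$, Lamm \cite{La} found global smooth solutions
for small energy. Gastel \cite{Ga} and Wang \cite{W1} found global weak
solutions for arbitrary energy; see \cite{HLLW} for domains with boundary.
In 2009, Moser \cite{Mo} used time discretization to construct weak solutions
of a biharmonic map heat flow for $n\le8$. In higher dimensions, there is
Wang's theorem \cite{W2} for initial maps that are small in BMO. The
introduction of \cite{HHW} surveys these results.

For the flow of order $2m$,
\begin{equation}\label{flow}
  \d_tu+(-\Delta)^mu\perp T_uN,
\end{equation}
Gastel \cite{Ga} covers the dimensions $n\le2m$, and Huang and Wang \cite{HW}
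cover small data in BMO. The elliptic theory shows where the trouble lies.
For spheres, polyharmonic maps satisfy conservation laws that pass to weak
limits in every dimension \cite{GSZ}. For general targets, the conservation
laws of Rivi\`ere \cite{Ri}, Lamm and Rivi\`ere \cite{LR}, and de Longueville
and Gastel \cite{LG} live in dimension $n=2m$. So do the regularity theorem
in \cite{GS} and the compactness theorem in \cite{Zh}. All of these start
from the smallness of a scale invariant norm. For $n>2m$, the energy does not
provide such smallness.

In this paper, we remove the restrictions on the dimension.
{\em For all $m$ and $n$, every closed target $N$, and every initial map of
finite energy, the flow \eqref{flow} has a global weak solution which
satisfies the energy inequality.} The domain may be any Riemannian
manifold, for example a closed one, $\R^n$, or a bounded domain with
Dirichlet conditions. Along a sequence of times tending to infinity, the
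solution converges weakly to a weakly polyharmonic map. On closed domains, it
agrees with the smooth solution as long as there is one. The precise
statement is Theorem~\ref{ex}. Its existence part holds for the gradient
flows of all the energies
\[
  E(u):=\frac1p\int_M|\nabla^mu|^p\,dv,\qquad 1<p<\infty,
\]
with $mp\ge2$, which is no restriction if $m\ge2$. For $m=1$, this is the
$p$-harmonic map flow. There, weak solutions are due to Chen, Hong and
Hungerb\"uhler \cite{CHH} for spheres, to Hungerb\"uhler \cite{Hu} for $p=n$,
and to Misawa \cite{Mi} for general targets. In that case we obtain a new
proof.

Like Moser, we discretize time. At a typical time, we then have a sequence
of maps $u_k$ which solve the polyharmonic map equation with right-hand
sides $f_k$ bounded in $L^2$. The usual approach would be to prove a
monotonicity formula and an $\eps$-regularity theorem, and to deduce strong
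convergence away from a small closed set. This meets two obstacles. The
monotonicity formulas for $m=2$ \cite{CWY,An}, and for $m=3$ in a range of
dimensions \cite{Bl}, come from calculations specific to those orders. More
seriously, the scale invariant quantity for the right-hand side is
$r^{4m-n}\int_{B_r}|f_k|^2$. If $n>4m$, it may be large on tiny balls that
become dense as $k\to\infty$. For $m=2$, this happens just beyond the
dimension $8$ reached in \cite{Mo}.

We therefore do without $\eps$-regularity. Our compactness theorem,
Theorem~\ref{co}, says that the equation passes to weak limits as soon as the
right-hand sides converge weakly in $L^1$ and the inner variations are
bounded as measures. It holds for all $m$, $n$ and $p$. The first ingredient
is a monotonicity inequality for all orders (Theorem~\ref{mo}). It has an
error factor $e^{\Psi(x)}$ depending on the center $x$. We have no pointwise
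bound for $\Psi$, but Carleson's embedding theorem bounds its integral with
respect to the energy measure. This is enough to show that the $u_k$ have
uniformly small mean oscillation outside sets of small capacity. The second
ingredient is a moving frame (Theorem~\ref{ga}) whose estimates at a point
depend only on balls centered at that point. Thus it does not matter how the
exceptional sets are distributed.

Moving frames were brought into the subject by H\'elein \cite{He}. Ours is
obtained by parallel transport along the mollifications of the map, an idea
close to Tao's caloric gauge for wave maps \cite{Ta}. It is estimated by
splitting the scales as in Hedberg's inequality \cite{Hd}.

\section{Preliminaries}

Throughout, $m,n\in\N$ and $1<p<\infty$. The domain $(M,g)$ is a smooth
$n$-dimensional Riemannian manifold without boundary, not necessarily
complete, with volume element $dv$. The target $N\subset\R^L$ is a smooth
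closed submanifold, and $\Pi$ is the nearest point projection of a tubular
neighborhood onto $N$. For $y\in N$, we let $P(y)$ be the orthogonal
projection onto $T_yN$, and $P^\perp:=I-P$. We extend $P$ to a smooth
compactly supported map from $\R^L$ to the symmetric matrices, with
$P=P\circ\Pi$ near $N$. The Levi-Civita connection $\nabla$ of $M$ acts on
$\R^L$-valued maps componentwise.

Most of our work takes place in a {\em chart}, which identifies a
neighborhood of $\overline{B_4}\subset\R^n$ with an open subset of $M$.
There, balls, mean values, Sobolev norms and the derivatives $D^\ell$ are the
Euclidean ones. We have
\begin{equation}\label{chr}
  \nabla^\ell u=D^\ell u+\sum_{i=1}^{\ell-1}\Gamma_{\ell,i}D^iu
\end{equation}
with smooth coefficients $\Gamma_{\ell,i}$. Unless stated otherwise,
constants $c$ depend only on $m,n,p,N$ and the chart. Given
$u\in W^{m,p}(B_4,\R^L)$, we write
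\[
  w:=1+\sum_{\ell=1}^m|D^\ell u|,\qquad \mu:=w^p\,dx,\qquad
  \osc(u;x,r):=\fint_{B_r(x)}\Big|u-\fint_{B_r(x)}u\Big|.
\]

\subsection{Facts about Sobolev spaces}\label{facts}

{\bf (1) Products and compositions. }On a ball, the Gagliardo-Nirenberg
inequality \cite{Ni} states that
\begin{equation}\label{GN}
  \|D^\ell z\|_{L^{mp/\ell}}\le c\|z\|_{L^\infty}^{1-\ell/m}
  \|z\|_{W^{m,p}}^{\ell/m}\qquad(1\le\ell\le m).
\end{equation}
By H\"older's inequality, it implies
\[
  \|z_1z_2\|_{W^{m,p}}\le c\|z_1\|_{L^\infty}\|z_2\|_{W^{m,p}}
  +c\|z_2\|_{L^\infty}\|z_1\|_{W^{m,p}}.
\]
It also implies that composition with a smooth function is a $C^1$ map of
$W^{m,p}\cap L^\infty$ to itself which preserves bounded sets.

{\bf (2) Mean values. }For concentric balls and $r/2\le s\le r$,
Poincar\'e's inequality for $|z|$ gives
\begin{equation}\label{poi}
  \fint_{B_s}|z|\le\fint_{B_r}|z|+cr\fint_{B_r}|Dz|.
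\end{equation}
We also use the standard interpolation inequality
\begin{equation}\label{int}
  r^\ell\fint_{B_r(x)}|D^\ell z|\le c\,\osc(z;x,r)+cr^m\fint_{B_r(x)}|D^mz|
  \qquad(1\le\ell\le m).
\end{equation}

{\bf (3) Carleson's embedding theorem. }Let $\nu$ be a Borel measure on
$\R^n\times(0,\infty)$ with $\nu(B_r(x)\times(0,r])\le Kr^n$ for all $x$ and
$r$. If $1<a<\infty$, then
\[
  \int\Big(\fint_{B_r(x)}|z|\Big)^a\,d\nu(x,r)\le c(n,a)K\int_{\R^n}|z|^a\,dx.
\]
See \cite[Chapter II, \S\,2]{St}.

{\bf (4) Lipschitz truncation. }Let $z\in W^{m,p}(\R^n)$, and let $Z$ be the
Hardy-Littlewood maximal function of $\sum_{\ell=0}^m|D^\ell z|$. For every
$T>0$, there is $v\in W^{m,\infty}(\R^n)$ with
$\|v\|_{W^{m,\infty}}\le cT$ and $v=z$ almost everywhere on $\{Z\le T\}$.
This is a classical consequence of Whitney's extension theorem, see
\cite{Li,BH}.

{\bf (5) Cutoff functions. }Sets of small capacity will be removed with the
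following lemma.

\begin{lemma}\label{cut}
Let $U_0,U_1,\ldots\subset\R^n$, let $U_j'$ be the open
$2^{-j}$-neighborhood of $U_j$, and assume $\sum_j2^{jmp}|U_j'|<\infty$. For
every $K\in\N$, there is $\zeta\in W^{m,p}(\R^n,[0,1])$ which equals $1$ at
every point lying in at least $K$ of the sets $U_j$, and satisfies
\[
  \|\zeta\|_{W^{m,p}}^p\le cK^{-p}\sum_j2^{jmp}|U_j'|.
\]
\end{lemma}

{\bf Proof.} Choose smooth $\zeta_j:\R^n\to[0,1]$ supported in $U_j'$, with
$\zeta_j=1$ on $U_j$ and $|D^\ell\zeta_j|\le c2^{j\ell}$. Let $T$ be smooth
and nondecreasing, with $T(0)=0$ and $T=1$ on $[1,\infty)$. Put
$\zeta^J:=T(K^{-1}\sum_{j\le J}\zeta_j)$. If $j\le J$ is the largest index
with $x\in U_j'$, the chain rule gives
$|D^\ell\zeta^J(x)|\le cK^{-1}2^{j\ell}$ for $0\le\ell\le m$. If there is no
such index, $\zeta^J$ vanishes near $x$. Hence all $\zeta^J$ obey the
asserted estimate, and so does their increasing limit $\zeta$.\qed

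\subsection{A gauge by parallel transport}

For $u\in W^{m,p}(B_4,N)$ and $x\in B_1$, we let
\[
  G(x):=\sup_{0<t\le1}\fint_{B_t(x)}w\;\ge\;1.
\]
The maximal theorem gives $\|G\|_{L^p(B_1)}\le c\|w\|_{L^p(B_4)}$. We will
construct a matrix $e$ whose columns span $T_uN$. At points of small
oscillation and large $G$, the tensor $\nabla^me$ will be almost normal and
$\nabla^mu$ almost tangential. The construction itself needs no smallness.

\begin{theorem}\label{ga}
There is $\del_0\in(0,1)$ such that for every $u\in W^{m,p}(B_4,N)$ and
$\tau\in(0,1]$ we find $Q=Q[u,\tau]\in W^{m,p}(B_1,SO(L))$ with the following
properties. Here $e:=P(u)Q$, and the constants do not depend on $\tau$.

(i) For $1\le\ell\le m$, we have
$|D^\ell u|+|D^\ell Q|+|D^\ell e|\le cG^{\ell/m}$ almost everywhere.

(ii) Let $0<\del\le\del_0$. At almost every $x\in B_1$ for which
\begin{equation}\label{good}
  \sup_{t\le\tau}\osc(u;x,t)\le\del\quad\mbox{and}\quad
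  G(x)\ge(\del\tau)^{-m},
\end{equation}
we have $|P^\perp(u)\nabla^mu|+|P(u)\nabla^me|\le c\del G$.

(iii) If $u_k\wto u$ in $W^{m,p}(B_4,N)$, then $Q[u_k,\tau]\to Q[u,\tau]$ in
$L^p(B_1)$.
\end{theorem}

{\bf Proof.} Fix a mollifier $\vartheta\in C_c^\infty(B_1)$. For $x\in B_1$
and $0<t\le\tau$, let $u_t(x):=\int\vartheta(y)u(x-ty)\,dy$ and
$P_t:=P(u_t)$. We write $\d_0:=\d_t$ and define the skew-symmetric matrices
\[
  K_\alpha:=[\d_\alpha P_t,P_t]\qquad(\alpha=0,\ldots,n).
\]
Let $Q_t(x)\in SO(L)$ solve the ordinary differential equation
\[
  \d_tQ_t=K_0Q_t,\qquad Q_\tau=I.
\]
It is smooth in $(x,t)$. For $\alpha=1,\ldots,n$, we define $\omega_\alpha$ by
\begin{equation}\label{om}
  \d_\alpha Q_t=K_\alpha Q_t+Q_t\omega_\alpha.
\end{equation}
Then $\omega_\alpha=-K_\alpha$ at $t=\tau$, and differentiation gives
\begin{align}\label{curv}
  \d_t\omega_\alpha&=Q_t^T\big(\d_\alpha K_0-\d_tK_\alpha+[K_0,K_\alpha]\big)Q_t
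  \nonumber\\
  &=Q_t^T\big(2[\d_tP_t,\d_\alpha P_t]+[K_0,K_\alpha]\big)Q_t.
\end{align}
The point is that the last expression is bilinear in $\d_tu_t$ and
$\d_\alpha u_t$.

Fix $x$ with $G(x)<\infty$. We treat two cases at once. In the first, $x$ is
arbitrary and $\del:=1$. In the second, $x$ satisfies \eqref{good}. Define
$\lambda\in(0,1]$ by
\[
  \del\lambda^{-m}=G(x),
\]
and let $\bar t:=\max\{t,\lambda\}$. In the second case,
$\lambda\le\del\tau$. In both cases we have $\osc(u;x,t)\le c\del$ for all
$t\le\max\{\tau,\lambda\}$, in the first one because $N$ is bounded. We
claim that, at $x$,
\begin{equation}\label{ut}
  |D^\ell u_t|+|D^{\ell-1}\d_tu_t|\le c\del\,\bar t^{-\ell}
  \qquad(1\le\ell\le m,\ 0<t\le\tau).
\end{equation}
For $t\ge\lambda$, this follows by putting all derivatives on the mollifier.
For $t\le\lambda$, we put them on $u$. This bounds the left-hand side by
$cm_\ell$, where $m_\ell:=\sup_{s\le\lambda}\fint_{B_s(x)}|D^\ell u|$. We have
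$m_m\le\del\lambda^{-m}$. For $\ell<m$, iterating \eqref{poi} and then using
\eqref{int} gives
\[
  m_\ell\le\fint_{B_\lambda(x)}|D^\ell u|+c\lambda m_{\ell+1}
  \le c\del\lambda^{-\ell}+c\lambda m_{\ell+1}.
\]
Downward induction yields $m_\ell\le c\del\lambda^{-\ell}$, and \eqref{ut} is
proven. By the chain rule, it also holds with $P_t$ in place of $u_t$.

Next we show that, at $x$ and for $1\le\ell\le m$,
\begin{equation}\label{Qt}
  |D^{\ell-1}\omega|\le c\del^2\,\bar t^{-\ell}
  +c\del\max\{\tau,\lambda\}^{-\ell},\qquad
  |D^\ell Q_t|\le c\del\,\bar t^{-\ell}.
\end{equation}
Assume this for all smaller $\ell$, which is no assumption if $\ell=1$. Then
\eqref{curv} and \eqref{ut} give
$|D^{\ell-1}\d_t\omega|\le c\del^2\,\bar t^{-\ell-1}$. We have
$\int_t^\infty\max\{s,\lambda\}^{-\ell-1}\,ds\le2\bar t^{-\ell}$, so
integration from $\tau$ to $t$ proves the first inequality. The second
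follows by differentiating \eqref{om} $\ell-1$ times.

Now we let $t\to0$. Since $|\d_tQ_t|\le c|\d_tu_t|\le cG$, the limit
$Q:=\lim_{t\to0}Q_t$ exists almost everywhere, and
\begin{equation}\label{tail}
  |Q-Q_t|\le ctG.
\end{equation}
Let $e_t:=P_tQ_t$. The first case of \eqref{ut} and \eqref{Qt} shows that
$u_t,Q_t,e_t$ satisfy the bounds in (i). Hence they converge weakly in
$W^{m,p}(B_1)$ to $u,Q,e$. Pointwise bounds by a fixed function are preserved
under weak convergence, which proves (i). In the situation of (iii), the
mollifications converge smoothly for $t$ in compact subsets of $(0,\tau]$.
Thus the corresponding $Q_t$ converge uniformly for fixed $t$, and (iii)
follows from \eqref{tail}.

It remains to prove (ii). If $x$ satisfies \eqref{good}, then
${\rm dist}(u_t(x),N)\le c\del$ for $t\le\tau$. For small $\del_0$, it
follows that $P_t^2=P_t$ near $x$. This implies
$[K_\alpha,P_t]=\d_\alpha P_t$ and $P_tK_\alpha P_t=0$. By \eqref{om}, we have
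$\d_\alpha e_t=K_\alpha e_t+e_t\omega_\alpha$ near $x$, and hence
\[
  P_t\,\d_\alpha e_t=e_t\omega_\alpha.
\]
We differentiate this $m-1$ times. Because of $\lambda\le\del\tau$,
\eqref{Qt} gives $|D^{\ell-1}\omega|\le c\del^2\lambda^{-\ell}$ at $x$. We
also have $|D^\ell P_t|+|D^\ell e_t|\le c\del\lambda^{-\ell}$. Therefore
\[
  |P_tD^me_t|\le c|D^{m-1}(e_t\omega)|
  +c\sum_{\ell=1}^{m-1}|D^\ell P_t||D^{m-\ell}e_t|
  \le c\del^2\lambda^{-m}=c\del G.
\]
Since $P_tD^me_t\wto P(u)D^me$ in $L^p$, the same bound holds for $P(u)D^me$
at almost all points satisfying \eqref{good}. At almost all those points,
\eqref{ut} also gives $|D^\ell u|\le c\del\lambda^{-\ell}$. Differentiating
$P^\perp(u)Du=0$, we find
\[
  |P^\perp(u)D^mu|\le c\sum_{\ell=1}^{m-1}|D^\ell(P(u))||D^{m-\ell}u|
  \le c\del G.
\]
Finally, by \eqref{chr} and (i), replacing $D^m$ by $\nabla^m$ causes an
error of at most $cG^{1-1/m}\le c\del G$.\qed

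\section{Polyharmonic maps and their variations}

\subsection{Outer variations}\label{outer}

We write $S(u):=|\nabla^mu|^{p-2}\nabla^mu$ and
\[
  E'(u)\ph:=\int_M\<S(u),\nabla^m\ph\>\,dv.
\]
A {\em test field\/} along $u\in W^{m,p}_{\rm loc}(M,N)$ is a compactly
supported $\ph\in W^{m,p}\cap L^\infty(M,\R^L)$ with $\ph\in T_uN$ almost
everywhere. By Section \ref{facts}\,(1), $E'(u)\ph$ is the derivative of the
energy along the variation $\Pi(u+s\ph)$. Given $f\in L^1_{\rm loc}(M,\R^L)$,
we consider the equation
\begin{equation}\label{EL}
  E'(u)\ph=\int_M\<f,\ph\>\,dv\qquad
  \mbox{for all test fields $\ph$ along $u$.}
\end{equation}
Solutions with $f=0$ are called {\em weakly polyharmonic}, a name that we keep
for $p\ne2$.

For every $\xi\in C_c^\infty(M,\R^L)$, the map $P(u)\xi$ is a test field.
Hence the tangential part $P(u)f$, which is all that enters \eqref{EL}, is
determined by $u$. Differentiating $P^\perp(u)du=0$ shows that
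$P^\perp(u)\nabla^mu$ is a smooth function of $x,u,Du,\ldots,D^{m-1}u$. If we
insert $\ph=P(u)\xi$ in \eqref{EL} and use this fact together with Leibniz'
rule, we obtain the usual explicit Euler-Lagrange system in the sense of
distributions.

\subsection{Inner variations}

Let $X$ be a smooth compactly supported vector field on $M$, with flow $F_s$.
We let $\d_XE(u):=\frac{d}{ds}\big|_{s=0}E(u\circ F_s)$, the energy being
taken over a compact neighborhood of the support of $X$. We say that the
{\em inner variations of $u$ are bounded by\/} a Radon measure $\sigma$ if
\[
  |\d_XE(u)|\le\int|X|\,d\sigma\qquad\mbox{for all }X.
\]
For a smooth solution of \eqref{EL}, this holds with $\sigma=|f||du|\,dv$.
Stationary maps have $\sigma=0$.

We now work in a chart and let
\[
  \kappa:=n-mp.
\]
For $x\in B_2$, let $\rho(y):=|y-x|_{g(x)}$. We fix a smooth nonincreasing
$\chi:[0,\infty)\to[0,1]$ and $j_0\in\N$ with the following property. For all
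$x\in B_2$ and $0<r\le1$, the function $\chi(\rho/r)$ has compact support in
$B_r(x)$ and equals $1$ on $B_{2^{-j_0}r}(x)$. Define
\[
  \Phi_x(r):=r^{-\kappa}\int\chi(\rho/r)\,|\nabla^mu|^p\,dv.
\]

\begin{lemma}\label{rad}
Assume the inner variations of $u\in W^{m,p}(B_4,\R^L)$ are bounded by
$\sigma$. For $x\in B_2$ and $0<r\le1$, we have
\[
  -r\Phi_x'(r)\le cr^{-\kappa}\Big(r(\mu+\sigma)(B_r(x))
  +\sum_{\ell=1}^{m-1}r^{\ell-m}\int_{B_r(x)}w^{p-1}|D^\ell u|\,dy\Big).
\]
\end{lemma}

{\bf Proof.} Write $A:=\nabla^mu$ and, with summation over $b$,
\[
  (DX\star A)_{a_1\ldots a_m}:=\sum_{i=1}^m\d_{a_i}X^b\,
  A_{a_1\ldots a_{i-1}ba_{i+1}\ldots a_m}.
\]
In the integral $E(u\circ F_s)$, we change variables by $F_s$. Afterwards
only derivatives of $u$ up to order $m$ occur, with coefficients smooth in
$s$, and we may differentiate under the integral. By the chain rule, the
$s$-derivative of $(D^k(u\circ F_s))\circ F_s^{-1}$ at $s=0$ is
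$DX\star D^ku$ plus contractions of $D^{k-\ell+1}X$ with $D^\ell u$, where
$1\le\ell<k$. The derivatives of the metric and of the coefficients in
\eqref{chr} contribute terms containing $X$ undifferentiated. We obtain
\begin{equation}\label{iv}
  \d_XE(u)=\int\Big(|A|^{p-2}\<A,DX\star A\>-\frac1p|A|^p\div X\Big)\,dv+R(X),
\end{equation}
where $\div$ is the Euclidean divergence and
\begin{equation}\label{rest}
  |R(X)|\le c\int\Big(|X|w^p+w^{p-1}\sum_{\ell=1}^{m-1}
  \sum_{i=1}^{m-\ell+1}|D^\ell u||D^iX|\Big)\,dy.
\end{equation}
We take $X(y):=\chi(\rho/r)\xi$ with $\xi:=y-x$. Then
$|D^iX|\le cr^{1-i}$, so $|\d_XE(u)|+|R(X)|$ is bounded by $c$ times the
bracket in the assertion. Moreover,
\[
  \d_aX^b=\chi\del_a^b+\frac{\chi'}{r\rho}\,g_{ak}(x)\xi^k\xi^b,\qquad
  \div X=n\chi+\frac\rho r\chi'.
\]
Let $A^{(i)}$ be the contraction of the $i$-th slot of $A$ with $\xi$. On
$B_r(x)$, we have $|g-g(x)|\le cr$, and therefore
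\[
  \<A,DX\star A\>\le m\chi|A|^2+\frac{\chi'}{r\rho}\sum_{i=1}^m|A^{(i)}|^2
  +cr|A|^2\le(m\chi+cr)|A|^2.
\]
Thus $p$ times the integral in \eqref{iv} is at most
\[
  \int\Big(-\kappa\chi-\frac\rho r\chi'\Big)|A|^p\,dv+cr\mu(B_r(x))
  =r^{\kappa+1}\Phi_x'(r)+cr\mu(B_r(x)),
\]
which proves the lemma.\qed

\subsection{The heat flow}

Let $V$ be the completion of $C_c^\infty(M,\R^L)$ in the norm
$\|z\|_{L^2}+\|\nabla^mz\|_{L^p}$. This is a reflexive space. By \eqref{chr}
and interpolation, it embeds continuously into $W^{m,p}_{\rm loc}$. It contains
all compactly supported maps in $W^{m,p}\cap L^\infty$. Given
$u_0\in W^{m,p}_{\rm loc}(M,N)$ with $E(u_0)<\infty$, we let
\[
  {\cal A}:=\{u\in u_0+V:\ u\in N\mbox{ almost everywhere}\}.
\]
By Rellich's theorem, ${\cal A}$ is closed under weak convergence in $u_0+V$.
If $M$ is closed, then ${\cal A}=W^{m,p}(M,N)$. If $M$ is a smooth bounded
domain, the elements of ${\cal A}$ have the Dirichlet data of $u_0$ up to
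order $m-1$.

A {\em global weak solution\/} of the heat flow with initial map $u_0$ is a
map $u:[0,\infty)\to{\cal A}$ of bounded energy such that
\[
  u(t)=u_0+\int_0^t\d_tu(s)\,ds,\qquad\d_tu\in L^2(M\times(0,\infty)),
\]
and such that $u(t)$ solves \eqref{EL} with $f=-\d_tu(t)$ for almost every
$t$. Note that $\d_tu\in T_uN$ almost everywhere, since $u$ is absolutely
continuous on almost every time line. For $p=2$ and $M\subset\R^n$, this is
the weak form of \eqref{flow}.

\section{A monotonicity inequality}

We continue to work in a chart. For $x\in B_2$ and integers $j\ge0$, let
\[
  \Theta_j(x):=2^{j\kappa}\mu(B_{2^{-j}}(x)),\qquad
  \Theta_j^*(x):=\max_{0\le i\le j}2^{i-j}\Theta_i(x).
\]
The first quantity is the scaled energy. The second also takes the larger
scales into account, as is needed to control the lower derivatives. The
target plays no role in this section.

\begin{theorem}\label{mo}
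Assume the inner variations of $u\in W^{m,p}(B_4,\R^L)$ are bounded by
$\sigma$.

(i) There is a Borel function $\Psi:B_2\to[0,\infty]$ with
\[
  \int_{B_2}\Psi\,d\mu\le c(\mu+\sigma)(B_4)
\]
such that for all $x\in B_2$ and $0\le i\le j$,
\begin{equation}\label{mon}
  \Theta_j^*(x)\le ce^{\Psi(x)}\Theta_i^*(x).
\end{equation}
Moreover, $\osc(u;x,t)^p\le c\Theta_j^*(x)$ whenever
$2^{-j-1}<t\le2^{-j}$.

(ii) For every $\eps\in(0,1)$ and $\Lambda_0>0$, there is $\tau\in(0,1]$,
independent of $u$ and $\sigma$, with the following property. If
$(\mu+\sigma)(B_4)\le\Lambda_0$, there is $\eta\in W^{m,p}(B_1,[0,1])$ with
\[
  \|1-\eta\|_{W^{m,p}(B_1)}\le\eps,\qquad
  \sup_{t\le\tau}\osc(u;x,t)\le\eps\quad\mbox{wherever }\eta(x)>0.
\]
\end{theorem}

{\bf Proof of Theorem \ref{mo} (ii).} We assume (i) for the moment. In this
proof, constants may depend on $\Lambda_0$. By the last statement of (i),
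there is $\theta>0$, depending on $\eps$, such that $\Theta_j^*(x)\le\theta$
implies $\osc(u;x,t)\le\eps$ for $2^{-j-1}<t\le2^{-j}$. We will choose a large
number $\Lambda$, then a large integer $J$ with $2^{-J}\Lambda\le\theta$, and
let $\tau:=2^{-2J}$. We have to make $\eta$ vanish on
\[
  \Sigma:=\{x\in B_1:\ \Theta_j^*(x)>\theta\mbox{ for some }j\ge2J\}.
\]

Consider any family of balls $B_{2^{-j}}(x)$ with $x\in B_1$ and
$\Theta_j(x)\ge a>0$, all contained in a Borel set $Y\subset B_2$. Vitali's
lemma gives a disjoint subfamily whose fivefold enlargements cover all the
balls. Its radii satisfy $\sum r^\kappa\le\mu(Y)/a$. We group the enlarged
balls by radius and apply Lemma~\ref{cut} with $K=1$. This gives a cutoff
function $\zeta$ which equals $1$ on all balls of the family, with
$\|\zeta\|_{W^{m,p}}^p\le c\mu(Y)/a$.

We use this twice. Let $\zeta_1$ belong to the family of all balls with
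$\Theta_j(x)\ge\Lambda$. Let $\zeta_2$ belong to the family of all balls with
$\Theta_j(x)\ge\theta$ which are contained in $\{\Psi>\Lambda\}$. Since
$\mu(\{\Psi>\Lambda\})\le c/\Lambda$, we have
\begin{equation}\label{z12}
  \|\zeta_1\|_{W^{m,p}}^p\le\frac c\Lambda,\qquad
  \|\zeta_2\|_{W^{m,p}}^p\le\frac c{\theta\Lambda}.
\end{equation}

Now let $x\in\Sigma$ with $\zeta_1(x)<1$ and $\zeta_2(x)<1$. Then
$\Theta_i(x)<\Lambda$ for all $i$. There are $j\ge2J$ and $i\le j$ with
$2^{i-j}\Theta_i(x)>\theta$. It follows that $\Theta_i(x)>\theta$, and that
$i>J$ because of $2^{-J}\Lambda\le\theta$. Since $\zeta_2(x)<1$, there is
$y\in B_{2^{-i}}(x)$ with $\Psi(y)\le\Lambda$. Using
$B_{2^{-i}}(x)\subset B_{2^{1-i}}(y)$ and \eqref{mon} at $y$, we get
\[
  \theta\le c\Theta_{i-1}^*(y)\le ce^\Lambda\Theta_{k+1}^*(y)
  \qquad\mbox{for }0\le k<J.
\]
For $1\le\ell\le J$, inclusion of balls gives
$\Theta_\ell(y)\le c\Theta_{\ell-1}(x)$. Since $w\ge1$, we also have
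$\Theta_0(y)\le\Lambda_0\le c\Theta_0(x)$. Hence
$\Theta_{k+1}^*(y)\le c\Theta_k^*(x)$, and we have shown
\[
  \Theta_k^*(x)\ge a:=c^{-1}\theta e^{-\Lambda}\qquad\mbox{for }0\le k<J.
\]
Choose $k_0\in\N$ with $2^{-k_0}\Lambda<a$. For every $k<J$, there must then
be an $\ell\ge0$ with $k-k_0<\ell\le k$ and $\Theta_\ell(x)\ge a$. We take
$J=k_0K$ with $K\in\N$. Then $x$ lies in at least $K$ of the sets
\[
  U_\ell:=\{x'\in B_1:\ \Theta_\ell(x')\ge a\},\qquad0\le\ell<J.
\]
A disjoint family of balls of radius $2^{-\ell}$ centered in $U_\ell$ has at
most $2^{\ell\kappa}\Lambda_0/a$ members. Taking a maximal one, we see that
$2^{\ell mp}|U_\ell'|\le c/a$. Lemma~\ref{cut} provides $\zeta_3$, equal to $1$
at all the points $x$ under consideration, with
\begin{equation}\label{z3}
  \|\zeta_3\|_{W^{m,p}}^p\le\frac{ck_0}{a}K^{1-p}.
\end{equation}
The function $\eta:=(1-\zeta_1)(1-\zeta_2)(1-\zeta_3)$ vanishes on $\Sigma$,
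and $\|1-\eta\|_{W^{m,p}}\le c\sum_i\|\zeta_i\|_{W^{m,p}}$ by Section
\ref{facts}\,(1). In view of \eqref{z12} and \eqref{z3}, it suffices to choose
first $\Lambda$ and then $K$ large enough.\qed

{\bf Proof of Theorem \ref{mo} (i).} We first estimate the error terms in
Lemma~\ref{rad} by means of an exponent below $p$. Fix $q$ and define $s$ by
\[
  \max\Big\{1,\,p-1,\,\frac{np}{n+1}\Big\}<q<p,\qquad\frac{p-1}q+\frac1s=1.
\]
Then $p<s<\infty$ and $\frac1s>\frac1q-\frac1n$, so that $W^{1,q}$ embeds into
$L^s$ on balls. Fix $x\in B_2$, write $B^j:=B_{2^{-j}}(x)$, and let
\[
  h_j:=2^{-jm}\Big(\fint_{B^j}w^q\Big)^{1/q},\qquad
  H_j:=\sum_{i=0}^j2^{i-j}h_i,\qquad
  a_{\ell,j}:=2^{-j\ell}\fint_{B^j}|D^\ell u|.
\]
We have $a_{m,j}\le h_j$ and $a_{\ell,0}\le h_0$. For $1\le\ell<m$,
\eqref{poi} gives $a_{\ell,j+1}\le2^{-\ell}a_{\ell,j}+ca_{\ell+1,j}$. Solving
this recursion by downward induction on $\ell$, we find
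\begin{equation}\label{alj}
  a_{\ell,j}\le c\sum_{i=0}^j2^{\ell(i-j)}h_i\le cH_j\qquad(1\le\ell\le m).
\end{equation}
Sobolev's inequality and another downward induction show that, for
$1\le\ell<m$,
\begin{equation}\label{Ls}
  2^{-j\ell}\Big(\fint_{B^j}|D^\ell u|^s\Big)^{1/s}
  \le ca_{\ell,j}+c2^{-j(\ell+1)}\Big(\fint_{B^j}|D^{\ell+1}u|^q\Big)^{1/q}
  \le cH_j.
\end{equation}
Fix $\gamma\in(1,p)$. H\"older's inequality gives
$H_j^p\le c\sum_{k\le j}2^{\gamma(k-j)}h_k^p$. It also gives
$h_k^p\le c\Theta_k\le c2^{i-k}\Theta_i^*$ for $k\le i$. Since $\gamma>1$, we
conclude that
\begin{equation}\label{Hj}
  H_j^p\le c\Theta_j^*,\qquad
  \sum_{k=i}^jH_k^p\le c\Theta_i^*+c\sum_{k=i}^jh_k^p.
\end{equation}
For $2^{-j-1}<t\le2^{-j}$, we have $\osc(u;x,t)\le ca_{1,j}$. Hence
\eqref{alj} and \eqref{Hj} prove the last statement of (i).

By Lemma~\ref{rad}, H\"older's inequality and \eqref{Ls}, we have for
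$2^{-k-1}\le r\le2^{-k}$
\begin{equation}\label{dPhi}
  -r\Phi_x'(r)\le c2^{k(\kappa-1)}(\mu+\sigma)(B^k)+cH_k^p.
\end{equation}
Clearly $\Phi_x(2^{-i})\le c\Theta_i$. Conversely, \eqref{chr} gives
$w\le c|\nabla^mu|+1+c\sum_{\ell=1}^{m-1}|D^\ell u|$. Using \eqref{Ls} and
$2^{-km}\le h_k$, we get
\begin{equation}\label{TPhi}
  \Theta_{k+j_0}\le c\Phi_x(2^{-k})+cH_k^p.
\end{equation}
We define the relative errors
\[
  \beta_k(x):=\frac{h_k^p+2^{k(\kappa-1)}(\mu+\sigma)(B^k)}{\Theta_k^*}.
\]
Integrating \eqref{dPhi} and using \eqref{Hj} and \eqref{TPhi}, we obtain
\[
  \Theta_j\le c\Theta_i^*+c\sum_{k=i}^{j-1}\beta_k\Theta_k^*
\]
for $j\ge i+j_0$. For $i\le j<i+j_0$, this is trivially true. The right-hand
side is nondecreasing in $j$, and
$\Theta_j^*\le\max\{\Theta_i^*,\Theta_{i+1},\ldots,\Theta_j\}$. Hence we may
replace $\Theta_j$ by $\Theta_j^*$ on the left. The discrete Gronwall lemma
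now gives \eqref{mon} with
\[
  \Psi:=c\sum_{k=0}^\infty\beta_k.
\]

It remains to integrate $\Psi$. Since $\Theta_k^*\ge2^{k\kappa}\mu(B^k)$,
the second summand in $\beta_k$ contributes at most
\[
  2^{-k}\int_{B_2}\frac{(\mu+\sigma)(B_{2^{-k}}(x))}{\mu(B_{2^{-k}}(x))}\,d\mu(x)
  =2^{-k}\int_{B_4}\int_{B_2\cap B_{2^{-k}}(y)}
  \frac{d\mu(x)}{\mu(B_{2^{-k}}(x))}\,d(\mu+\sigma)(y).
\]
The inner integral is at most $c(n)$, because its domain is a union of $c(n)$
sets of diameter less than $2^{-k}$, each of which contributes at most $1$.
The sum over $k$ is therefore bounded by $c(\mu+\sigma)(B_4)$.

For the first summand, we consider the measure
\[
  \nu:=\sum_{k=0}^\infty\frac{2^{-kmp}}{\Theta_k^*(x)}\,
  \mu|_{B_2}(dx)\otimes\del_{2^{-k}}(dr)
\]
on $\R^n\times(0,\infty)$. The key observation is that $\nu$ is a Carleson
measure, with a constant independent of $u$. Indeed, let $Y\subset B_2$ be a
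Borel set of diameter less than $2^{-i}$, where $i\ge0$. For $x\in Y$ and
$k\ge i$, we have
$\Theta_k^*(x)\ge2^{i-k}\Theta_i(x)\ge2^{i-k}2^{i\kappa}\mu(Y)$. Since $mp>1$,
it follows that
\[
  \nu(Y\times(0,2^{-i}])\le\sum_{k\ge i}2^{-kmp}\,2^{k-i}\,2^{-i\kappa}
  \le c2^{-in}.
\]
Covering $B_r(x)\cap B_2$ by boundedly many such sets, we get
$\nu(B_r(x)\times(0,r])\le cr^n$ for all $x$ and $r$. We apply Section
\ref{facts}\,(3) to $w^q$, extended by zero outside $B_4$, with the exponent
$p/q>1$. The result is
\[
  \int_{B_2}\sum_{k=0}^\infty\frac{h_k^p}{\Theta_k^*}\,d\mu
  =\int\Big(\fint_{B_r(x)}w^q\Big)^{p/q}d\nu(x,r)\le c\mu(B_4),
\]
and the theorem is proven.\qed

\section{Weak compactness}

We now combine Theorems \ref{ga} and \ref{mo}. There is no restriction on
$m$, $n$ or $p\in(1,\infty)$, and no smallness assumption.

\begin{theorem}\label{co}
Let $u_k\in W^{m,p}_{\rm loc}(M,N)$ solve \eqref{EL} with right-hand sides
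$f_k$, and let the inner variations of $u_k$ be bounded by $\sigma_k$. Assume
that
\[
  u_k\wto u\mbox{ in }W^{m,p}_{\rm loc},\qquad
  f_k\wto f\mbox{ in }L^1_{\rm loc},
\]
and that the $\sigma_k$ are uniformly bounded on every compact set. Then $u$
solves \eqref{EL} with right-hand side $f$.
\end{theorem}

If $n\le mp$, the assumption on the inner variations can be dropped, since
then $\kappa\le0$ and \eqref{mon} is trivial with $\Psi=0$. This is the
setting of the compactness theorems in critical dimensions \cite{Be,W3,Zh}.
If $mp\ge2$, then \eqref{GN} bounds $du_k$ in $L^2_{\rm loc}$. In that case the
assumption holds, in every dimension, for smooth maps $u_k$ whose right-hand
sides are bounded in $L^2$.\\

{\bf Proof.} Let $\ph$ be a test field along $u$. By a partition of unity, we
may assume that $\ph$ has compact support in the ball $B_1$ of a chart. In
this proof, constants may depend on $\ph$ and on the bounds for the
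sequences. Write $S_k:=S(u_k)$ and $S:=S(u)$. By Lemma~\ref{ae} below, we may
assume that $u_k\to u$ and $\nabla^mu_k\to\nabla^mu$ almost everywhere on
$B_1$.

Fix $\eps\in(0,\del_0]$. Theorem~\ref{mo}\,(ii) gives a number $\tau$
independent of $k$, and a cutoff function $\eta_k$ for each $u_k$. Using this
$\tau$ in Theorem~\ref{ga}, we let
\[
  e_k:=P(u_k)Q[u_k,\tau],\qquad\psi:=Q[u,\tau]^T\ph,\qquad
  \ph_k:=\eta_ke_k\psi.
\]
Then $\ph_k$ is a test field along $u_k$. By Theorem~\ref{ga}\,(i), the maps
$e_k$, $\psi$ and $\ph_k$ are bounded in $W^{m,p}\cap L^\infty$,
independently of both $k$ and $\eps$. Along a subsequence, $\eta_k$ converges
weakly and almost everywhere to some $\eta$ with $0\le\eta\le1$ and
$\|1-\eta\|_{W^{m,p}}\le\eps$. By Theorem~\ref{ga}\,(iii), we may also assume
$e_k\psi\to P(u)\ph=\ph$ almost everywhere. Thus $\ph_k\to\eta\ph$ weakly in
$W^{m,p}$, and boundedly almost everywhere. The $f_k$ are equiintegrable on
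$B_1$, so Egorov's theorem gives
\begin{equation}\label{rhs}
  \int\<S_k,\nabla^m\ph_k\>\,dv=\int\<f_k,\ph_k\>\,dv
  \;\to\;\int\<f,\eta\ph\>\,dv.
\end{equation}

We split the left-hand side according to the size of $\nabla^mu_k$. Let
$\chi_R:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,R]$ and to $0$
on $[2R,\infty)$. By dominated convergence,
$\chi_R(|\nabla^mu_k|)S_k$ converges strongly in $L^{p/(p-1)}(B_1)$. Hence
\begin{equation}\label{low}
  \int\chi_R(|\nabla^mu_k|)\<S_k,\nabla^m\ph_k\>\,dv
  \;\to\;\int\chi_R(|\nabla^mu|)\<S,\nabla^m(\eta\ph)\>\,dv.
\end{equation}
The left-hand sides of \eqref{rhs} and \eqref{low} differ by at most
$\int_{Y_k}|\<S_k,\nabla^m\ph_k\>|\,dv$, where
\[
  Y_k:=\{x\in B_1:\ |\nabla^mu_k|>R\},\qquad|Y_k|\le cR^{-p}.
\]
Leibniz' rule gives
\[
  |\nabla^m\ph_k-\eta_k(\nabla^me_k)\psi|
  \le c\sum_{\ell=1}^m|\nabla^\ell\eta_k||\nabla^{m-\ell}(e_k\psi)|
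  +c\sum_{\ell=1}^m|\nabla^{m-\ell}e_k||\nabla^\ell\psi|.
\]
By \eqref{GN} and H\"older's inequality, the $L^p$-norm of the first sum is at
most $c\eps^{1/m}$. The $L^p(Y_k)$-norm of the second sum is at most
$c\sum_\ell\|\nabla^\ell\psi\|_{L^{mp/\ell}(Y_k)}$. Since $\psi$ does not
depend on $k$, this tends to $0$ as $R\to\infty$, uniformly in $k$.

The remaining term is the critical one. Let $G_k$ be the function $G$ for
$u_k$. Almost everywhere on $Y_k$, we have $G_k\ge R/c$, which exceeds
$(\eps\tau)^{-m}$ if $R$ is large. Thus Theorem~\ref{ga}\,(ii) applies with
$\del=\eps$ almost everywhere on $Y_k\cap\{\eta_k>0\}$. On this set,
\[
  |P^\perp(u_k)S_k|=|\nabla^mu_k|^{p-2}|P^\perp(u_k)\nabla^mu_k|
  \le c(\eps+\eps^{p-1})G_k^{p-1}.
\]
Here, if $p<2$, we have bounded the middle expression by
$|P^\perp(u_k)\nabla^mu_k|^{p-1}$. Splitting into tangential and normal parts,
we find on the same set
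\begin{align*}
  |\<S_k,(\nabla^me_k)\psi\>|
  &\le c|S_k||P(u_k)\nabla^me_k|+c|P^\perp(u_k)S_k||\nabla^me_k|\\
  &\le c(\eps+\eps^{p-1})G_k^p.
\end{align*}
The $G_k$ are bounded in $L^p(B_1)$. Altogether, we have
\[
  \limsup_{R\to\infty}\ \sup_k\int_{Y_k}|\<S_k,\nabla^m\ph_k\>|\,dv
  \le c(\eps^{1/m}+\eps^{p-1}).
\]
We compare \eqref{rhs} with \eqref{low} and let $R\to\infty$. This yields
\[
  \Big|E'(u)(\eta\ph)-\int\<f,\eta\ph\>\,dv\Big|\le c(\eps^{1/m}+\eps^{p-1}).
\]
As $\eps\to0$, the maps $\eta\ph$ stay bounded in $W^{m,p}\cap L^\infty$ and
converge to $\ph$ in measure, hence weakly in $W^{m,p}$. This gives
\eqref{EL}. Only the following lemma is left to prove.\qed

\begin{lemma}\label{ae}
Assume $u_k\wto u$ in $W^{m,p}(B_4,N)$, where $u_k$ solves \eqref{EL} with
right-hand sides bounded in $L^1(B_4)$. Then a subsequence satisfies
$\nabla^mu_k\to\nabla^mu$ almost everywhere on $B_1$.
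\end{lemma}

{\bf Proof.} We adapt the familiar Lipschitz truncation argument (see for
example \cite{DMS}) to the constraint. Constants may depend on the bounds for
the sequences. We may assume that the derivatives of $u_k$ of order less than
$m$ converge almost everywhere. Let $z_k$ be the product of $u_k-u$ with a
fixed function in $C_c^\infty(B_3)$ that equals $1$ on $B_2$. Let $Z_k$ be its
maximal function as in Section \ref{facts}\,(4). Then
\[
  \sum_{i=0}^\infty2^{ip}|\{Z_k>2^i\}|\le c\|Z_k\|_{L^p}^p\le c.
\]
Fix $\eps>0$. For each $k$, one of the first $c\eps^{-p}+1$ summands is at
most $\eps^p$. Hence there are $T\ge1$ and a subsequence for which
$Y_k:=\{Z_k>T\}$ satisfies $T^p|Y_k|\le\eps^p$.

Let $v_k$ be the truncation of $z_k$ at level $T$. A further subsequence
converges in $C^{m-1}(\overline{B_2})$ to some $v$ with
$\|v\|_{W^{m,\infty}}\le cT$. Since $z_k\to0$ almost everywhere, almost every
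point with $v\ne0$ lies in $Y_k$ for all large $k$. By Fatou's lemma,
$T^p|\{v\ne0\}|\le\eps^p$. It follows that
\begin{equation}\label{small}
  \|\nabla^mv\|_{L^p(B_2)}+\|\nabla^mv_k\|_{L^p(B_2\cap Y_k)}\le c\eps.
\end{equation}
Let $\xi\in C_c^\infty(B_2,[0,1])$ equal $1$ on $B_1$. We test the equation
for $u_k$ with $\xi P(u_k)(v_k-v)$. Since $P(u_k)$ is bounded in $W^{m,p}$ and
$v_k-v\to0$ in $C^{m-1}$, we get
\[
  \int\xi\<S(u_k),P(u_k)\nabla^m(v_k-v)\>\,dv\to0.
\]
Almost everywhere on $B_2\setminus Y_k$, we have
$\nabla^mv_k=\nabla^m(u_k-u)$, and this is bounded by $cT$. By Section
\ref{outer}, $P^\perp(u_k)\nabla^m(u_k-u)\to0$ almost everywhere. Its
$L^p(B_2\setminus Y_k)$-norm therefore tends to zero. Together with
\eqref{small}, this shows
\[
  \limsup_{k\to\infty}\Big|\int_{B_2\setminus Y_k}\xi
  \<S(u_k),\nabla^m(u_k-u)\>\,dv\Big|\le c\eps.
\]
Let $I_k:=\<S(u_k)-S(u),\nabla^m(u_k-u)\>\ge0$. Using
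$\nabla^m(u_k-u)\wto0$ and $|Y_k|\le\eps^p$, we obtain
\[
  \limsup_{k\to\infty}\int_{B_1}\min\{I_k,1\}\,dx
  \le\eps^p+c\eps+c\sup_{Y\subset B_2,\,|Y|\le\eps^p}\|S(u)\|_{L^{p/(p-1)}(Y)}
\]
along our subsequence. The right-hand side tends to $0$ with $\eps$. Hence
$I_k\to0$ almost everywhere on $B_1$ along a subsequence of the original
sequence. The map $A\mapsto|A|^{p-2}A$ is strictly monotone and coercive, so
the assertion follows.\qed

\section{Existence}

With Theorem~\ref{co} at hand, we can pass to the limit in the time
discretization.

\begin{theorem}\label{ex}
Assume $m,n\in\N$, $1<p<\infty$ and $mp\ge2$. Let $M$ be any $n$-dimensional
Riemannian manifold and $N\subset\R^L$ any smooth closed submanifold. Let
$u_0\in W^{m,p}_{\rm loc}(M,N)$ have finite energy.

(i) There is a global weak solution $u$ of the heat flow with initial map
$u_0$. For every $t\ge0$, it satisfies
\begin{equation}\label{en}
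  E(u(t))+\int_0^t\int_M|\d_tu|^2\,dv\,ds\le E(u_0).
\end{equation}
Moreover, $\nabla^mu(t)\to\nabla^mu_0$ in $L^p(M)$ as $t\to0$.

(ii) For this solution, there are times $t_j\to\infty$ such that $u(t_j)$
converges weakly in $W^{m,p}_{\rm loc}$ to a weakly polyharmonic map.

(iii) Assume that $p=2$, that $M$ is closed, and that there is a smooth
solution on $M\times[0,T]$ with initial map $u_0$. Then every weak solution
with initial map $u_0$ which satisfies \eqref{en} agrees with it on
$M\times[0,T]$.
\end{theorem}

{\bf Proof of Theorem \ref{ex} (i).} We write $\|\cdot\|$ and $(\cdot,\cdot)$
for the norm and the scalar product of $L^2(M)$, and $E_0:=E(u_0)$. We use
minimizing movements with De Giorgi's variational interpolation, cf.\
\cite[Chapter 3]{AGS}. Fix $h>0$ and let $u^0:=u_0$. Given $u^{i-1}$ and
$0<s\le h$, the direct method provides a minimizer $u^{i,s}$ for
\[
  J_i(s):=\min_{z\in{\cal A}}\Big(E(z)+\frac1{2s}\|z-u^{i-1}\|^2\Big)
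  \le E(u^{i-1}).
\]
We let $u^i:=u^{i,h}$ and $f^{i,s}:=(u^{i-1}-u^{i,s})/s$.

Compactly supported outer and inner variations stay in ${\cal A}$. The outer
ones show that $u^{i,s}$ solves \eqref{EL} with right-hand side $f^{i,s}$. By
\eqref{GN} and $mp\ge2$, the differentials $du^{i,s}$ are bounded in
$L^2_{\rm loc}$ in terms of $E_0$. Hence the $L^2$-term is differentiable under
inner variations, too, and
\[
  \d_XE(u^{i,s})=(f^{i,s},du^{i,s}(X)).
\]
Thus the inner variations of $u^{i,s}$ are bounded by a measure whose mass on
a compact set $K$ is at most $c(K,E_0)\|f^{i,s}\|$.

As a function of $1/s$, $J_i$ is concave, so it is locally Lipschitz on
$(0,h]$. The function $s'\mapsto E(u^{i,s})+\frac1{2s'}\|u^{i,s}-u^{i-1}\|^2$
touches $J_i$ from above at $s$. Hence $J_i'(s)=-\frac12\|f^{i,s}\|^2$ for
almost every $s$. Integration gives
\[
  E(u^i)+\frac h2\|f^{i,h}\|^2+\frac12\int_0^h\|f^{i,s}\|^2\,ds\le E(u^{i-1}).
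\]
For $t=(i-1)h+s$ with $0<s\le h$, we define
\[
  u_h(t):=u^i,\quad f_h(t):=f^{i,h},\qquad
  \tilde u_h(t):=u^{i,s},\quad\tilde f_h(t):=f^{i,s}.
\]
Summing over $i$, we obtain for all $t>0$
\begin{equation}\label{den}
  E(u_h(t))+\frac12\int_0^t\big(\|f_h\|^2+\|\tilde f_h\|^2\big)\,ds\le E_0.
\end{equation}
We fix a sequence $h\to0$ along which $f_h\wto f$ in
$L^2(M\times(0,\infty))$, and define
\[
  u(t):=u_0-\int_0^tf(s)\,ds.
\]
Both $u_h(t)$ and $\tilde u_h(t)$ differ from $u_0-\int_0^tf_h\,ds$ by at most
$c\sqrt{hE_0}$ in $L^2$, and their energy is at most $E_0$. For every $t$, they
therefore converge to $u(t)$ weakly in $u_0+V$. In particular,
$u(t)\in{\cal A}$ and $E(u(t))\le E_0$, and $f=-\d_tu$ is tangential.
Theorem~\ref{co} now gives the following for every $t>0$.
\begin{quote}
$(*)$\quad If $f^*$ is the weak $L^2$-limit of a subsequence of $f_h(t)$ or of
$\tilde f_h(t)$, then $u(t)$ solves \eqref{EL} with right-hand side $f^*$.
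\end{quote}
By \eqref{den} and Fatou's lemma, $\liminf_h\|\tilde f_h(t)\|$ is finite for
almost every $t$. For those $t$, the map $u(t)$ solves \eqref{EL} with a
tangential right-hand side $\bar f(t)$ satisfying
\begin{equation}\label{slope}
  \|\bar f(t)\|\le\liminf_{h\to0}\|\tilde f_h(t)\|.
\end{equation}

The subsequences in $(*)$ depend on $t$, so we still have to show
$\bar f=f$. Fix $\xi\in C_c^\infty(M,\R^L)$ and $T>0$, and let
\[
  b_h(t):=(f_h(t),P(u(t))\xi),\qquad b(t):=E'(u(t))(P(u(t))\xi).
\]
The function $b$ is bounded. It is measurable because $u$ is weakly
continuous, hence strongly measurable, with values in $W^{m,p}_{\rm loc}$. By
$(*)$, we have $b_h(t)\to b(t)$ along every subsequence for which
$\|f_h(t)\|$ stays bounded. For fixed $R\ge1$, the functions
$(b_h-b){\bf 1}_{\{\|f_h\|\le R\}}$ therefore tend to zero pointwise and
boundedly. On the other hand, \eqref{den} gives
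\[
  \int_0^T|b_h-b|\,{\bf 1}_{\{\|f_h\|>R\}}\,dt
  \le c\int_0^T\|f_h\|\,{\bf 1}_{\{\|f_h\|>R\}}\,dt\le\frac cR,
\]
with $c$ independent of $h$ and $R$. Hence $b_h\to b$ in $L^1(0,T)$. But
$b_h\wto(f,P(u)\xi)=(f,\xi)$ in $L^2(0,T)$. Thus
$(\bar f(t),\xi)=b(t)=(f(t),\xi)$ for almost every $t$. Letting $\xi$ run
through a countable set dense in $L^2$, we find $\bar f(t)=f(t)=-\d_tu(t)$ for
almost every $t$. Hence $u$ is a global weak solution.

We now let $h\to0$ in \eqref{den}. For the first two terms we use weak lower
semicontinuity, and for the third one Fatou's lemma and \eqref{slope}. This
proves \eqref{en}. As $t\to0$, we have $\nabla^mu(t)\wto\nabla^mu_0$ and
$E(u(t))\le E_0$. By uniform convexity of $L^p$, the convergence is
strong.\qed

{\bf Proof of Theorem \ref{ex} (ii).} By \eqref{den} and Fatou's lemma,
$\liminf_h\|f_h(t)\|^2$ is integrable over $(0,\infty)$. We can thus choose
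$t_j\to\infty$ and then $h_j\to0$ such that $\|f_{h_j}(t_j)\|\to0$ and
$u_{h_j}(t_j)-u(t_j)\to0$ in $L^1_{\rm loc}$. After passing to a subsequence,
$u_{h_j}(t_j)$ and $u(t_j)$ have a common weak limit in $W^{m,p}_{\rm loc}$. It
is weakly polyharmonic by Theorem~\ref{co}, applied to $u_{h_j}(t_j)$.\qed

{\bf Proof of Theorem \ref{ex} (iii).} This is a relative energy argument,
similar to the one for wave maps in \cite{S3}. Let $u$ be the weak solution,
$\bar u$ the smooth one, and $z:=u-\bar u$. We write a dot for $\d_t$, and
constants may depend on $\bar u$ and $T$. With
${\cal L}:=(\nabla^m)^*\nabla^m$, the field
$\lambda:=\dot{\bar u}+{\cal L}\bar u$ is smooth and normal along $\bar u$.
The symmetric matrix $A:=P(u)-P(\bar u)$ satisfies
\[
  P(u)\lambda=A\lambda,\qquad P^\perp(u)\dot{\bar u}=-A\dot{\bar u},\qquad
  \|A\|_{W^{m,2}}\le c\|z\|_{W^{m,2}}.
\]
The last estimate follows from the chain rule and from \eqref{GN}, used for
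all orders up to $m$, since $z$ is bounded.

The function $E'(u)\bar u=(u,{\cal L}\bar u)$ is absolutely continuous in $t$.
Testing the equation for $u$ with $P(u)\dot{\bar u}$, and recalling that
$\dot u$ is tangential, we find
\[
  \frac d{dt}E'(u)\bar u=(\dot u,\lambda-\dot{\bar u})+E'(u)\dot{\bar u}
  =-2(\dot u,\dot{\bar u})+I,
\]
where $I:=(\dot u,A\lambda)-E'(u)(A\dot{\bar u})$. We insert $u=z+\bar u$ and
use $E'(\bar u)(A\dot{\bar u})=(\lambda-\dot{\bar u},A\dot{\bar u})$. The terms
$(\dot{\bar u},A\lambda)$ cancel, and
$(\dot{\bar u},A\dot{\bar u})=-\|A\dot{\bar u}\|^2$. This leaves
\[
  I=(\dot z,A\lambda)-E'(z)(A\dot{\bar u})-\|A\dot{\bar u}\|^2,
  \qquad|I|\le\frac12\|\dot z\|^2+c\|z\|_{W^{m,2}}^2.
\]
Now $E(z)=E(u)+E(\bar u)-E'(u)\bar u$. Using \eqref{en} for $u$ and the energy
identity for $\bar u$, we obtain
\[
  E(z(t))+\int_0^t\|\dot z\|^2\,ds\le-\int_0^tI\,ds
  \le\frac12\int_0^t\|\dot z\|^2\,ds+c\int_0^t\|z\|_{W^{m,2}}^2\,ds.
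\]
Since $\|z(t)\|^2\le T\int_0^t\|\dot z\|^2\,ds$, this implies
$\|z(t)\|_{W^{m,2}}^2\le c\int_0^t\|z\|_{W^{m,2}}^2\,ds$. By Gronwall's lemma,
$z=0$.\qed

For $p=2$, the polyharmonic energy is often taken to be
$\frac12\int|\Delta^{m/2}u|^2\,dv$, where $\Delta^{m/2}$ means
$\nabla\Delta^{(m-1)/2}$ for odd $m$. On flat domains, this gives the same
flow \eqref{flow}. On a closed curved manifold, commuting derivatives and
integrating by parts shows that this energy equals $E+K$. Here $K(u)$ is the
integral of a quadratic form in $\nabla u,\ldots,\nabla^{m-1}u$ with smooth
coefficients. Theorems \ref{co} and \ref{ex} hold for $E+K$ with the same
proofs, for three reasons. First, the inner variation of $K$ obeys the bound
\eqref{rest}, so Lemma~\ref{rad} is unchanged. Second,
$K'(u_k)\ph_k\to K'(u)\ph$ whenever $u_k\wto u$ and $\ph_k\wto\ph$ in
$W^{m,2}$. Hence the extra term passes to the limit in \eqref{rhs} and in
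Lemma~\ref{ae}. Third, $E+K$ is a nonnegative quadratic form which, together
with the $L^2$-norm, controls the $W^{m,2}$-norm. Thus \eqref{flow} also has
global weak solutions on every closed manifold when $\Delta$ is the
Laplace-Beltrami operator.

The solutions of Chen and Struwe are moreover smooth outside a small closed
subset of space-time. We do not prove a result of this kind for $m\ge2$ and
$n>2m$. One obstacle is that the energy flux contains derivatives of order
$2m-1$, so the usual local energy inequality is not available. Our proof also
leaves open the flows of the intrinsic polyharmonic energies, which do not
control the $W^{m,2}$-norm in high dimensions.

\end{document}
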